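\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}\newcommand{\EE}{\mathbb{E}}
\newcommand{\BB}{\mathbb{B}}\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}\newcommand{\fI}{\mathfrak{I}}
\newcommand{\eps}{\epsilon}\newcommand{\bi}{\mathbf{i}}

\title{Quenched large deviations for random walk\\ in a random environment with traps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
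\maketitle

\begin{abstract}
We consider random walk with bounded steps in an i.i.d.\ environment on $\Z^d$, $d\ge2$. Transition probabilities may vanish, no moment of their logarithms is assumed, and there may be finite sets that the walk cannot leave.

We prove the quenched large deviation principle (LDP) for the pair empirical measure of the environment Markov chain. The only laws left out are those that percolate but stop doing so under arbitrarily small dilution. The rate function is the lower semicontinuous regularization of a relative entropy. In general it is random and non-convex, and for elliptic environments it is the one found by Y\i lmaz. When infinitely many sites can be reached, the mean velocity satisfies the LDP with a deterministic convex rate function.

The proof uses a theorem of Grimmett--Marstrand type for directed environments, which we establish without symmetry or positive association.
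\end{abstract}

\section*{Introduction}

Fix $d\ge2$ and a finite set $\cR\subset\Z^d$ of steps, which may contain $0$. An environment $\omega=(\omega_x)_{x\in\Z^d}$ assigns a probability vector $\omega_x=(\pi(x,x+z))_{z\in\cR}$ to each site. Environments form a compact space $\Omega$, with shifts $(T_x\omega)_y=\omega_{x+y}$. The quenched law $P_x^\omega$ is that of the Markov chain $(X_n)$ with $X_0=x$ and transition probabilities $\pi$.

Under $\PP$, the vectors $\omega_x$ are i.i.d. We assume that
\[p:=\min_{z\in\cR}\PP(\pi(0,z)>0)>0\]
and that $\cR$ generates the group $\Z^d$. We also assume that $\omega_0$ is not a.s.\ constant, since that case is Sanov's theorem. Our object is the pair empirical measure
\[\nu_n:=\frac1n\sum_{k=0}^{n-1}\delta_{T_{X_k}\omega,\,X_{k+1}-X_k}\in M_1(\Omega\times\cR).\]
A sequence $(Q_n)$ satisfies the LDP with a lower semicontinuous rate function $I$ if $\limsup\frac1n\log Q_n(F)\le-\inf_FI$ for closed $F$ and $\liminf\frac1n\log Q_n(O)\ge-\inf_OI$ for open $O$.

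A \emph{path} is a sequence of sites with increments in $\cR$. It is \emph{open} if all its transition probabilities are positive. It lies \emph{inside} a set $D$ if all its vertices are in $D$, and it goes \emph{through} $D$ if all but possibly the last one are. Write $x\to y$ if an open path leads from $x$ to $y$, and put $\cC_x^+:=\{y:x\to y\}$ and $\cC_x^-:=\{y:y\to x\}$.

Closed Euclidean balls are denoted by $\BB(x,r)$, with $\BB_r:=\BB(0,r)$, and $B:=\max_{\cR}|z|$. The positive constants $c$ and $K$ may change from line to line.

\section{Statement of results}

\subsection{Previous results}

For $d\ge2$, the quenched LDP for $X_n/n$ goes back to Zerner \cite{Zer} and Varadhan \cite{Var}, and Rosenbluth \cite{Ros} gives a variational formula for its rate. Y\i lmaz \cite{Yil} proves the LDP for $\nu_n$ in stationary ergodic environments satisfying
\begin{equation}\label{moment}
\EE|\log\pi(0,z)|^{d+\alpha}<\infty\quad\text{for some }\alpha>0\text{ and all }z\in\cR.
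\end{equation}
His rate function is the double Fenchel--Legendre transform of an entropy. Rassoul-Agha and Sepp\"al\"ainen \cite{RS} extend this to the process level, and together with Y\i lmaz \cite{RSY} they treat general step sets. These works require $\pi(0,z)>0$ a.s.\ for a deterministic set of steps that generates the lattice.

Forbidden steps have been allowed in particular models. Berger, Mukherjee and Okamura \cite{BMO} prove the LDP for the pair empirical measure of simple random walk on supercritical percolation clusters. Mourrat \cite{Mou} treats the velocity of simple random walk among hard obstacles. Garet, Gou\'er\'e and Marchand \cite{GGM} find the growth rate of the number of open paths in supercritical oriented percolation.

General non-elliptic i.i.d.\ environments are studied by Holmes and Salisbury \cite{HS}, who determine when a nearest-neighbor walk gets stuck. We know of no published quenched LDP in that generality. Ergodicity alone cannot give one, because Chaika and Krishnan \cite{CK} construct an ergodic field of single arrows whose trajectories have no asymptotic direction.

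\subsection{Our results}

Let $(U_x)$ be i.i.d.\ uniform variables on $[0,1]$, independent of $\omega$. An \emph{$\eps$-path} is an open path through $\{x:U_x\ge\eps\}$. Let $\Theta(\eps)$ be the probability that an infinite self-avoiding $\eps$-path starts at $0$. Thus $\Theta(0)=\PP(|\cC_0^+|=\infty)$. The environment is \emph{supercritical} if $\Theta(\eps)>0$ for some $\eps>0$.

A site $x$ is \emph{alive} if $\cC_x^+$ is infinite, and \emph{accessible} if $\cC_x^-$ is infinite. The sites with both properties form the \emph{backbone}. Let $\Omega_\infty$ be the event that $0$ is in the backbone.

For $\mu\in M_1(\Omega\times\cR)$, let $\mu^1$ and $\mu^2$ be the laws of $\omega$ and $T_z\omega$. Call $\mu$ \emph{stationary} if $\mu^1=\mu^2$. Put
\[H(\mu):=\int\sum_{z\in\cR}\mathrm d\mu(\omega,z)\log\frac{\mathrm d\mu(\omega,z)}{\mathrm d\mu^1(\omega)\,\pi(0,z)}.\]
Let $\cM$ be the set of stationary $\mu$ with $\mu^1\ll\PP$ and $\mu^1(\Omega_\infty)=1$. Let $\fI_q$ equal $H$ on $\cM$ and $\infty$ elsewhere. This function is convex, so $\fI_q^{**}$ is its lower semicontinuous regularization.

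\begin{definition}
A \emph{chain} is a finite set $S\subset\cC_0^+$ such that $x\to y$ or $y\to x$ for all $x,y\in S$. A \emph{loop measure} on $S$ is a stationary $\alpha$ with $\alpha^1$ carried by $\{T_x\omega:x\in S\}$. The set $\cM(\omega)$ consists of
\begin{itemize}
\item[(i)] all loop measures on chains, and
\item[(ii)] if $0$ is alive, all $\beta\in\cM$ and all $t\alpha+(1-t)\beta$, where $0<t<1$, $\beta\in\cM$, and $\alpha$ is a loop measure on a chain each of whose sites is alive or accessible.
\end{itemize}
Let $\fI^\omega$ be the lower semicontinuous regularization of the function that equals $H$ on $\cM(\omega)$ and $\infty$ elsewhere.
\end{definition}

The shifts of $\omega$ are a.s.\ distinct, so a loop measure is simply a balanced probability vector on $S\times\cR$. In (ii) the two measures are mutually singular, and $H(t\alpha+(1-t)\beta)=tH(\alpha)+(1-t)H(\beta)$. Our main theorem is proved in Section \ref{sec:pair}.

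\begin{theorem}\label{main}
Suppose that the environment is supercritical or that $\Theta(0)=0$. Then, for $\PP$-a.e.\ $\omega$, $(P_0^\omega(\nu_n\in\cdot\,))_{n\ge1}$ satisfies the LDP with rate function $\fI^\omega$. If $\PP(\Omega_\infty)=1$, then $\fI^\omega=\fI_q^{**}$.
\end{theorem}

An environment in which all nearest-neighbor steps are a.s.\ open is supercritical and has $\PP(\Omega_\infty)=1$. So, for product measures, Theorem \ref{main} contains the main theorem of \cite{Yil} and removes both (\ref{moment}) and ellipticity from it.

\begin{remark}\label{example}
A Legendre transform cannot be the rate function in general. Suppose each site is either absorbing, with $\pi(x,x)=1$, or takes a simple random walk step. If $x\ne x'$ are absorbing sites in $\cC_0^+$, then $\fI^\omega$ vanishes at $\delta_{T_x\omega,0}$ and at $\delta_{T_{x'}\omega,0}$. It is infinite at their midpoint, since the walk is absorbed only once. For non-convexity in other reducible chains, see \cite{Dau}.
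\end{remark}

For $f\in C(\Omega\times\cR)$, set
\[\Gamma(f):=\sup_{\mu\in\cM}\{\langle f,\mu\rangle-H(\mu)\}.\]
Let $c_*\in[0,\infty]$ be the infimum of $H$ over stationary measures carried by finitely many shifts of $\omega$. It is a.s.\ constant by ergodicity, and it is $0$ if $\Theta(0)<1$. Write $f_\theta(\omega,z):=\langle\theta,z\rangle$. In Section \ref{sec:vel} we deduce

\begin{corollary}\label{velocity}
In a supercritical environment, for $\PP$-a.e.\ $\omega$ such that $0$ is alive, the laws $P_0^\omega(X_n/n\in\cdot\,)$ satisfy the LDP with the deterministic convex rate function
\[I_q(\xi)=\sup_{\theta\in\R^d}\big\{\langle\theta,\xi\rangle-\max(\Gamma(f_\theta),-c_*)\big\}.\]
\end{corollary}

Say that the environment \emph{branches} if, with positive probability, two distinct non-zero steps are open at $0$. Supercritical environments clearly branch. Section \ref{sec:notrap} proves the following converse in the absence of traps.

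\begin{proposition}\label{notrap}
If $\Theta(0)=1$ and the environment branches, then it is supercritical.
\end{proposition}

\begin{remark}
Theorem \ref{main} falls short of covering all i.i.d.\ laws. It omits those with $\Theta(0)>0$ and $\Theta(\eps)=0$ for every $\eps>0$. This property depends only on the law $\varrho$ of the set of open non-zero steps at $0$. Dilution replaces $\varrho$ by $(1-\eps)\varrho+\eps\delta_\emptyset$, so each ray from $\delta_\emptyset$ contains at most one omitted law. The omitted laws therefore form a Lebesgue-null subset of the simplex.

They include non-branching laws such as coalescing arrows $e_1,e_2$, for which $\cM(\omega)$ is empty and the stated formula is false. We have not been able to decide whether any branching law is omitted. For the model of Remark \ref{example}, this is the question of whether critical site percolation has an infinite cluster.
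\end{remark}

\section{Connectivity of supercritical environments}\label{sec:conn}

Fix $\sigma>0$ with $\Theta(6\sigma)>0$. The use of sprinkling follows Grimmett and Marstrand \cite{GM}, and the form of the gluing estimate is inspired by Kozma and Nitzan \cite{KN}. Adapting the shape of the blocks to a model without symmetry is an idea of \cite{BG,MT}. Here the shape is obtained as a fixed point.

\subsection{Sprinkling}

The definition of an $\eps$-path also makes sense for a function $\eps(\cdot)$ of the site. Call $(A,T,Q)$ \emph{$(\eps,M,\delta)$-good} if $A,T\subset Q$ and each $M$-element subset of $A\cap\Z^d$ is joined to $T$ by an $\eps$-path inside $Q$ with probability at least $1-\delta$.

\begin{lemma}\label{glue}
For each $\tau\in(0,1)$ there is $\chi\in(0,1)$ with the following property. Let $(A_i,T_i,Q_i)$, $1\le i\le n$, be $(\eps,M,\delta)$-good, with $Q_i$ bounded and disjoint, and let $\tau\le\eps(\cdot)\le\eps$. Let $\cC$ be the set of endpoints of those $\eps(\cdot)$-paths that start in a given set, lie inside a given bounded set and have at most a given number of steps.

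Let $F_i$ be the event that $|\cC\cap A_i|\ge M$ but no $(\eps(\cdot)-\tau)$-path inside $Q_i$ joins $\cC$ to $T_i$. Then $\PP(\bigcap_iF_i)\le\delta^{\chi n}$, also conditionally on the variables outside $\bigcup_iQ_i$.
\end{lemma}

\begin{proof}
Condition on those variables. Let $W_i$ be the set of sites joined to $T_i$ by an $\eps(\cdot)$-path inside $Q_i$, and put $W:=\bigcup_iW_i$. Let $\partial$ consist of the sites $x\in Q_i\setminus W_i$, for any $i$, such that $x+\cR$ meets $W_i$.

Given $W$, the variables $(\omega_x,U_x)$ with $x\notin W$ are independent. Only those with $x\in\partial$ have a changed law. They are conditioned on the event $N_x$ that no one-step $\eps(\cdot)$-path leads from $x$ to $W_i$. If $N_x'$ is the same event for $\eps(\cdot)-\tau$, then
\begin{equation}\label{sprinkle}
\PP(N_x)\ge\tau\quad\text{and}\quad\PP(N_x'\mid N_x)\le1-\tau p.
\end{equation}

On $F:=\bigcap_iF_i$, the set $\cC$ misses $W$, and $N_x'$ holds for all $x\in\cC\cap\partial$. The event $\{\cC=S\}$ depends only on the variables in $S$. Hence, for $S$ disjoint from $W$,
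\[\PP(\cC=S\mid W)\le\tau^{-|S\cap\partial|}\,\PP(\cC=S),\qquad\PP(\cC=S,F\mid W)\le(1-\tau p)^{|S\cap\partial|}\,\tilde\PP(\cC=S),\]
where $\tilde\PP$ is $\PP(\,\cdot\mid W)$ further conditioned on all the $N_x'$.

A fixed set with at least $M$ points in every $A_i$ misses $W$ with probability at most $\delta^n$. With $N:=|\cC\cap\partial|$, summing over $S$ therefore gives
\[\EE[\tau^N;F]\le\delta^n\quad\text{and}\quad\EE[(1-\tau p)^{-N};F]\le1.\]
Define $\chi$ by $\tau^\chi=(1-\tau p)^{1-\chi}$ and apply H\"older's inequality.
\end{proof}

Since $\cR$ generates $\Z^d$, for each $m$ there is $y^*\in\Z^d$ such that every site of $\BB(y^*,m)$ is a sum of steps. A large multiple of $\sum_{z\in\cR}z$ will do.

\begin{lemma}\label{sets}
Given $m$ and $\delta>0$, there are $M$ and $L$ with the following property. Let $Q$ be bounded with $0\in Q$. Suppose a $4\sigma$-path inside $Q$ joins $\BB_m$ to $T$ with probability at least $1-\delta$. Then each set $S$ of $M$ sites is joined to $T+S+\BB_L$ by a $3\sigma$-path inside $Q+S+\BB_L$ with probability at least $1-3\delta$.
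\end{lemma}

\begin{proof}
Let each site of $\BB(y^*,m)$ be a sum of at most $J$ steps, and put $L:=|y^*|+JB$. For $0\le j\le J$, let $W_j$ be the set of sites joined to $T+S+\BB_L$ by a $(4\sigma-j\sigma/J)$-path inside $Q+S+\BB_L$. Choose $S'\subset S$ with mutual distances above $2L$ and $|S'|\ge M/(3L+3)^{2d}$. Let $n_j$ count the points of $S'$ from which some path of at most $J-j$ steps, open or not, leads to $W_j$.

By translation invariance and Markov's inequality, $n_0\ge|S'|/2$ with probability at least $1-2\delta$. By (\ref{sprinkle}), given $W_j$, the variable $n_{j+1}$ dominates a binomial with parameters $n_j$ and $\sigma p/J$. So $n_J\ge1$ with probability at least $1-3\delta$ if $M$ is large.
\end{proof}

\subsection{A finite-size criterion}

Given a basis $x_1,\dots,x_d$ of $\R^d$, let $\|\cdot\|$ be the supremum norm of the coordinates in it, and let $D(y,r):=\{x:\|x-y\|\le r\}$.

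\begin{lemma}\label{moves}
There is $K_1$, depending only on $\cR$, such that for all $\eta,\delta>0$ one can find $M$ and linearly independent $x_1,\dots,x_d\in\Z^d$ for which
\begin{itemize}
\item[(a)] $\|z\|\le\eta/M$ for all $z\in\cR$, and
\item[(b)] $(D(y,r),D(y+x_i,r+\eta),D(y,r+K_1))$ is $(3\sigma,M,\delta)$-good for all $y,r,i$.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to prove this for small $\eta$ and $\delta$, with $K\eta$ and $K\delta^\chi$ in their place.

\emph{Disjoint paths.} We argue as in \cite{ACCFR}. Suppose there are fewer than $k$ disjoint open paths from $\BB_m$ to $\BB_n^c$ inside $\{U_x\ge5\sigma\}$. By Menger's theorem, fewer than $k$ sites of this set meet all such paths. All these sites have $U_x<6\sigma$ with conditional probability at least $\sigma^k$, and then no infinite $6\sigma$-path starts in $\BB_m$. By ergodicity, the probability of the last event tends to $0$ as $m\to\infty$. So for each $k$ there is $m$ such that, for all $n$, $k$ disjoint $5\sigma$-paths join $\BB_m$ to $\BB_n^c$ with probability at least $1/2$.

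Let $J:=\lceil3/\eta\rceil^d$. Choose $k$ with $(2J^2)^{-J^2/k}\ge1-\delta$, and then $m$ as above. Take $\chi$ from Lemma \ref{glue} with $\tau=\sigma$, and $M,L$ from Lemma \ref{sets} with $2\delta^\chi$ in place of $\delta$. Put $w:=4(m+L+MB)/\eta$. The number $n$ will be very large compared with all of these.

\emph{The shape.} For a closed symmetric convex set $E$ with $\BB_w\subset E\subset\BB_{4n}$, let $V(E)$ be the set of $x\in\Z^d$ such that, with probability at least $1-\delta$, a $5\sigma$-path inside $E\cap\BB_n$ joins $\BB_m$ to $x+\eta E$. Then $V(E)\subset\BB_{2n}$, and $V(E)$ increases with $E$. By Tarski's fixed point theorem, there is $E$ with
\begin{equation}\label{fixed}
E=\operatorname{conv}\big(\BB_w\cup2V(E)\cup-2V(E)\big).
\end{equation}

\emph{A long path inside $E$.} Cover the sites of $E$ by at most $J$ cells $x+\eta E$ with $x\in\Z^d$. Stop the $k$ disjoint paths when they first leave $\frac34E\cap\BB_{n/2}$. They then lie inside $E\cap\BB_n$. Classify a stopped path by the cell of its endpoint and by a cell containing the most of its vertices.

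Some class contains at least $k/J^2$ disjoint $5\sigma$-paths with probability at least $1/(2J^2)$. We use the van den Berg--Kesten--Reimer inequality \cite{Rei}, which says that, in a finite product space, the probability that events occur on disjoint sets of coordinates is at most the product of their probabilities. It shows that this class contains a $5\sigma$-path with probability at least $1-\delta$.

The centers of both cells of the class thus belong to $V(E)\subset\frac12E$. In particular the endpoints lie in $\frac34E$, so they must be outside $\BB_{n/2}$. Hence there is $x\in V(E)$ such that, with probability at least $1-\delta$, a $5\sigma$-path from $\BB_m$ inside $E$ visits at least $n/(3BJ)$ sites of $x+\eta E$.

\emph{Spanning.} For $z\in\cR$, put $y_z:=\lfloor w/B\rfloor z\in E$. Independent trials along straight paths show that $(x+\eta E,\,x+y_z+\eta E,\,2E)$ is $(5\sigma,M',\delta)$-good, for some $M'$ not depending on $n$. Take $n\ge3BJM'$ and apply Lemma \ref{glue}. For every $x'$ in
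\[V':=V(E)\cup\{x+y_z:z\in\cR\},\]
a $4\sigma$-path inside $2E$ then joins $\BB_m$ to $x'+\eta E$ with probability at least $1-2\delta^\chi$.

The finite set $V'$ spans $\R^d$. Choose $x_1,\dots,x_d\in V'$ with maximal absolute determinant. By Cramer's rule, $\|\cdot\|\le1$ on $V'$, and so $\|y_z\|\le2$. As $\BB_w\subset K\operatorname{conv}\{\pm y_z\}$, (\ref{fixed}) gives $\|\cdot\|\le K$ on $E$, with $K$ depending only on $\cR$. Finally $\BB_{L+MB}\subset\eta E$, which gives (a) and, by Lemma \ref{sets}, (b).
\end{proof}

\subsection{Renormalization}

Orient the edges of the square $\{0,\dots,N\}^2$ upwards and to the right. The \emph{level} of $(i,j)$ is $i+j$.

\begin{lemma}\label{contour}
There is an absolute constant $\delta_0>0$ with the following property. Suppose edges are closed at random, and any given $k$ edges are all closed with probability at most $\delta_0^k$. Let $1\le s<N$. Then, with probability at least $1-2^{-s}$, at least $s/4$ edge-disjoint oriented paths without closed edges lead from level $s$ to level $2N-s$.
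\end{lemma}

\begin{proof}
Let $U$ contain all sites of level at most $s$ and none of level at least $2N-s$. Its boundary contains a self-avoiding dual path, of length $k>s$, from the left or top side to the bottom or right side. Since $i-j$ does not decrease between its ends, at least $k/2$ of its steps go down or right, and these cross edges leaving $U$.

There are at most $2k3^k$ such dual paths of length $k$. The probability that for one of them half of these edges are closed is at most $\sum_{k>s}2k6^k\delta_0^{k/4}\le2^{-s}$. Otherwise, the max-flow min-cut theorem gives the paths.
\end{proof}

Choose $\kappa>0$ so that, given the set of open steps at $0$, all of them have $\pi(0,z)\ge\kappa$ with probability at least $1-\sigma$. Call a path \emph{firm} if all its transition probabilities are at least $\kappa$. There is then a coupling of the two directed graphs under which every $\sigma$-path is firm.

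Let $\cR_0$ be the set of $z\in\cR$ such that $-z$ lies in the convex cone generated by $\cR$. Sums of elements of $\cR_0$ form a group. Fix a linear form $\ell_0$ that vanishes on $\cR_0$ and is at least $1$ on $\cR\setminus\cR_0$, with $\ell_0=0$ if $\cR_0=\cR$. For a half-space $D$, write $\partial D:=D\cap((\Z^d\setminus D)+\cR)$.

\begin{proposition}\label{highway}
There are $K$ and rational linear forms $h,\ell_1,\dots,\ell_d$, the $\ell_i$ being linearly independent, such that each $\ell\in\mathcal F:=\{\pm\ell_1,\dots,\pm\ell_d\}$ has a non-empty open convex cone $C_\ell$ with the following property.

Let $g,g'$ be non-zero members of $\{h,\ell,\ell_0\}$. Then $g>0$ on $C_\ell$. If $y'-y\in C_\ell$ and $K\le s\le|y'-y|/K$, then with probability at least $1-e^{-s/K}$ there is a firm path of at most $K|y'-y|$ steps through $\{g\ge g(y)\}\cap\{g'<g'(y')\}$ that goes
\[\text{from }\ \BB(y,s)\cap\partial\{g\ge g(y)\}\ \text{ to }\ \BB(y',s)\cap\partial\{g'\ge g'(y')\}.\]
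\end{proposition}

We call such a path a \emph{highway} of width $s$ from $y$ to $y'$.

\begin{proof}
Work in the coordinates of the basis of Lemma \ref{moves}, whose parameters are chosen below. Put $h(y):=\sum_iy_i$ and $\ell_i(y):=2dy_i-h(y)$. Each $\ell\in\mathcal F$ is positive at some interior point $w_\ell$ of the unit simplex.

Choose $\rho=\rho(d)>0$ so that the points of $\{h=1\}$ within $\|\cdot\|$-distance $3\rho$ of $w_\ell$ have $\ell>0$ and lie in $\Delta:=\{h=1,\ \min_iw_i\ge2\rho\}$. Let $C_\ell$ be the cone over the points of $\{h=1\}$ at distance less than $\rho$ from $w_\ell$. For $w\in\Delta$, put $w_\pm:=w\pm\rho(x_1-x_2)$. Let $R:=5d+3/\rho$.

\emph{Composing moves.} There is $K_2$ such that, for any $\delta'>0$ and suitable $\eta,\delta$, the triples
\begin{equation}\label{block}
\big(D(y,2),\,D(y+Rw_\pm,1),\,D(y,K_2)\big)\quad\text{are }(2\sigma,8^dM,\delta')\text{-good}
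\end{equation}
for all $y\in\R^d$ and $w\in\Delta$.

Indeed, of any $8^dM$ sites in $D(y,2)$, some $M$ lie in a cube $D(y_0,1/4)$ with $\|y_0-y\|\le2$. Adding basis vectors one at a time, go from $y_0$ through points $y_1,y_2,\dots$ to within distance $1/2$ of $y+Rw_\pm$. This takes at most $N_0:=R+3d$ moves. Let $\eta\le\min(8^{-d},1/(8N_0))$.

By Lemma \ref{moves}(a), a path from $D(y_0,\frac14)$ to $D(y_j,\frac14+(2j-1)\eta)$ visits at least $M$ sites of $D(y_j,\frac14+2j\eta)$. So we may apply Lemma \ref{glue} once per move, with $\tau=\sigma/N_0$. The total probability of failure is at most $N_0\delta^\chi$, which proves (\ref{block}).

\emph{The planar network.} For $\bi=(i,j)\in\{0,\dots,N\}^2$, put
\[\Phi(\bi):=y+R(iw_++jw_-),\qquad A_\bi:=D(\Phi(\bi),2),\qquad Q_\bi:=D(\Phi(\bi),K_2).\]
Let $L_t$ be the union of the $Q_\bi$ of level $t$. Each site belongs to at most $K_3$ of the $L_t$, where $K_3$ does not depend on $\delta'$. Put $\tau:=\sigma/K_3$ and
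\[\eps_t(x):=2\sigma-\tau\,\#\{t'<t:x\in L_{t'}\}\ge\sigma.\]

Let $S$ be the union of the $A_\bi$ of level at most $s$. For $t\ge s$, let $\cC_t$ be the set of endpoints of $\eps_t$-paths from $S$ inside $L_0\cup\dots\cup L_t$ with at most $tK_4$ steps. Here $K_4$ bounds the number of sites in a block $Q_\bi$. Call $\bi$ \emph{occupied} if its level $t$ is less than $s$ or if $|\cC_t\cap A_\bi|\ge8^dM$. By Lemma \ref{moves}(a), all sites of level $s$ are occupied. Close the edges that lead from an occupied site to an unoccupied one.

Consider an edge from $\bi$, of level $t\ge s$, to $\bi'$. If an $(\eps_t-\tau)$-path inside $Q_\bi$ joins $\cC_t$ to $D(\Phi(\bi'),1)$, then $\bi'$ is occupied, again by Lemma \ref{moves}(a). So the edge can be closed only if the corresponding event $F_i$ of Lemma \ref{glue} occurs. Whether it is closed depends only on the variables in $L_0\cup\dots\cup L_{t+1}$.

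From any $k$ edges we can select at least $k/K_5$ such that blocks of the same level are disjoint, and $L_{t'}$ misses $L_0\cup\dots\cup L_{t+1}$ for any two selected levels $t<t'$. Apply Lemma \ref{glue} level by level, from the top down. The $k$ edges are all closed with probability at most $(\delta')^{\chi k/K_5}$. Since $\chi$ and $K_5$ do not depend on $\delta'$, we can now fix $\delta'$, and with it the basis, so that Lemma \ref{contour} applies.

Thus, with probability at least $1-2^{-s}$, a firm path of at most $KN$ steps joins $\BB(y,Ks)$ to $\BB(y+2NRw,Ks)$. It stays within bounded distance of the parallelogram spanned by the $\Phi(\bi)$.

\emph{Conclusion.} In particular $\ell_0\ge0$ on $\Delta$, and so $\ell_0>0$ on its relative interior unless $\ell_0=0$. For $w\in C_\ell\cap\Delta$, the forms $g,g'$ are therefore bounded below by a positive constant at $w_\pm$.

Apply the last estimate to the segment $[y,y']$ prolonged at both ends by a large multiple of $s$. Stop the path when it first enters $\{g'\ge g'(y')\}$, and start it just after its last earlier visit to $\{g<g(y)\}$. The shape of the parallelogram forces the new endpoints to lie within $Ks$ of $y$ and $y'$. It remains to rename $s$.
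\end{proof}

\subsection{Consequences}

\begin{lemma}\label{ptp}
After shrinking the cones, there are $c_0,K>0$ such that the following holds for $g,g'$ as in Proposition \ref{highway}. Let $a\in\{g\ge t\}$ and $b\in(\Z^d\cap\{g'<t'\})+\cR$ be sites with $b-a\in C_\ell$ and $|b-a|\ge K$. Then, with probability at least $c_0$, a firm path of at most $K|b-a|$ steps leads from $a$ to $b$ through $\{g\ge t\}\cap\{g'<t'\}$.
\end{lemma}

\begin{proof}
Fix a width $s$ at which highways exist with probability at least $1/2$. Let $y^*$ be as above for the radius $s$, and let $z,z'\in\cR$ maximize $g,g'$. Both maxima are positive. Put $y:=a+Jz+y^*$ and $y':=b-Jz'-y^*$.

For each site of $\BB(y,s)$, fix a path to it from $a$ that begins with $J$ steps $z$. For each site of $\BB(y',s)$, fix a path from it to $b$ that ends with $J$ steps $z'$. Let $D$ and $D'$ be the two sets of vertices, which have bounded size. For $J$ large, and then $|b-a|$ large, they are disjoint and, apart from $b$, they lie in the required region.

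Take a highway from $y$ to $y'$, and keep the piece between its last visit to $D$ before hitting $D'$ and that hitting time. Drop the requirement that its first step be firm. The existence of such a piece has probability at least $1/2$ and does not depend on the environment in $D\cup D'$. Given the piece, we complete it to a path from $a$ to $b$ by prescribing at most one firm step at each site of $D\cup D'$.
\end{proof}

Let one endpoint tend to infinity. For $g=h$, and for $g=\ell_0$ if $\ell_0\ne0$, each of the independent events
\begin{equation}\label{half}
\begin{gathered}
\{\text{open paths through }\{g\ge0\}\text{ join }0\text{ to infinitely many sites}\},\\
\{\text{open paths through }\{g<0\}\text{ join infinitely many sites to }0\}
\end{gathered}
\end{equation}
has probability at least $c_0$. Put $P_R:=\{x:\ell(x)\le R\text{ for all }\ell\in\mathcal F\}$.

\begin{lemma}\label{tails}
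For both signs, $\PP(\cC_0^\pm\text{ is finite and not contained in }\BB_R)\le Ke^{-cR^{1/3}}$.
\end{lemma}

\begin{proof}
Consider $\cC_0^+$. For $\ell\in\mathcal F$, choose $w,e\in\Z^d$ with $e\ne0$, $\ell(e)=0$ and $\BB(w,|e|)\subset C_\ell$. Let $y_i:=s^2w+ise$ for $1\le i\le s$. Let $G^\ell$ be the event that at least $c_0s/2$ of the $y_i$ are reached from $0$ by open paths of at most $Ks^2$ steps through $\{0\le\ell<s^2\ell(w)\}$. By Lemma \ref{ptp}, $\PP(G^\ell)\ge c_0/2$.

Put $j:=\lfloor\gamma s\rfloor$ with $\gamma>0$ small, and $t:=(s^2+j)\ell(w)$. Let $y'\to\infty$ in Proposition \ref{highway}. Except on an event of probability $Ke^{-cs}$, each $\BB(y_i+jw,j)$ contains a site $b_i\in\partial\{\ell\ge t\}$ that is alive using only $\{\ell\ge t\}$.

Given the environment outside the slab $\{s^2\ell(w)\le\ell<t\}$, each $y_i$ is joined to $b_i$ through the slab, in at most $Kj$ steps, with probability at least $c_0$. These events are independent if $\gamma$ is small. Therefore
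\begin{equation}\label{test}
\PP(G^\ell,\ \cC_0^+\text{ is finite})\le Ke^{-cs}.
\end{equation}

If $\cC_0^+\not\subset P_R$, use the environment in $P_R$ to select a site $b\notin P_R$ reached through $P_R$, and a form with $\ell(b)>R$. The event $T_b\omega\in G^\ell$ has conditional probability at least $c_0/2$, and it is decided in $P_{R+Ks^2}\setminus P_R$. Make this test in $s$ successive shells. The probability that $\cC_0^+$ crosses them all while every test fails is at most $(1-c_0/2)^s$. By (\ref{test}), the probability that a test succeeds at a site that is not alive is at most $Ks^{3d}e^{-cs}$.

For $\cC_0^-$, replace $w$ by $-w$ and let the paths run from $b_i$ to $y_i$ to $0$. Now $b_i$ is accessible through the half-space behind it. In each shell, select $b\notin P_R$, a step $z$ such that $b+z\to0$ inside $P_R$, and a form with $\ell(b)<-R$. The test also requires that $z$ be open at $b$. The estimates are unchanged.
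\end{proof}

\begin{lemma}\label{irreducible}
Let $A$ be an event of positive probability on which $0$ is accessible. Then a.s.\ every alive site is joined by an open path to some $x$ with $T_x\omega\in A$.
\end{lemma}

\begin{proof}
Suppose that the event $D$, that $0$ is alive but not so joined, has positive probability. Approximate $D$ and $A$ by events $D_R$ and $A_R$ that depend only on $P_R$. We may assume that on $D_R$ some $b\notin P_R$ is reached from $0$ through $P_R$. We may also assume that on $A_R$ some $a\in(\Z^d\setminus P_R)+\cR$ is joined to $0$ inside $P_R$.

On subevents carrying at least a fraction $1/(2d)$ of their probabilities, we have $\ell(b)>R$ and $a\in(\Z^d\cap\{\ell'<-R\})+\cR$ for fixed $\ell,\ell'\in\mathcal F$. Take sites $w\in C_\ell$ and $w'\in C_{\ell'}$, and put $y:=tw$ and $x:=y+tw'$ for a large integer $t$.

Use Lemma \ref{ptp} to join $b$ to $y$ through $\{\ell>R,\ h<h(y)\}$, and $y$ to $x+a$ through $\{h\ge h(y),\ \ell'<\ell'(x)-R\}$. These two regions, $P_R$ and $x+P_R$ are pairwise disjoint. Hence
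\[\PP(D,\ T_x\omega\in A,\ 0\to x)\ge\Big(\frac{c_0}{2d}\Big)^2\PP(D_R)\PP(A_R)-\PP(D_R\setminus D)-\PP(A_R\setminus A).\]
The right side is positive for large $R$, which contradicts the definition of $D$.
\end{proof}

\section{LDP for the pair empirical measure}\label{sec:pair}

\subsection{Logarithmic moment generating function}

In this subsection the environment is supercritical. Given $f\in C(\Omega\times\cR)$, the \emph{weight} of a path $(x_k)$ is
\[\prod_k\pi(x_k,x_{k+1})\,e^{f(T_{x_k}\omega,\,x_{k+1}-x_k)}.\]
Let $Z_n(x,y)$ be the total weight of the $n$-step paths from $x$ to $y$. Let $\cZ_n^f(x)$ be the total weight of the $n$-step paths from $x$ inside the backbone.

\begin{theorem}\label{lmgf}
Almost surely, $\limsup_n\frac1n\log\cZ_n^f(0)\le\Gamma(f)$ for all $f\in C(\Omega\times\cR)$.
\end{theorem}

By density, it suffices to treat a single $f$ that depends only on the environment in some $\BB_r$. A sequence of events holds \emph{with overwhelming probability} (w.o.p.) if the probabilities of the complements decay faster than every power of $n$. Define
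\[\Lambda(f):=\inf\{\lambda:\cZ_n^f(0)\le e^{\lambda n}\text{ w.o.p.}\}.\]
This is finite by Lemma \ref{ptp} and (\ref{half}), and convex in $f$ by H\"older's inequality. By the Borel--Cantelli lemma, we only need to show that $\Lambda(f)\le\Gamma(f)$.

Suppose not. Both sides change by at most $\|f'\|_\infty$ when $f'$ is added to $f$, and $\theta\mapsto\Lambda(f+f_\theta)$ is differentiable on a dense set. So we may assume that
\begin{equation}\label{contra}
\Lambda(f)=0,\qquad\Gamma(f)<-\lambda<0,\qquad v:=\nabla_\theta\Lambda(f+f_\theta)\big|_{\theta=0}\ \text{ exists}.
\end{equation}
We will derive a contradiction.

A union bound shows that, for each $\theta$ and $\eps>0$, w.o.p.
\begin{equation}\label{uniform}
\cZ_k^{f+f_\theta}(x)\le e^{k\Lambda(f+f_\theta)+\eps n}\quad\text{for all }k\le n\text{ and }|x|\le n^3.
\end{equation}
Apply Chebyshev's inequality at each time $k$, with $\theta$ a small positive or negative multiple of a coordinate vector. For every $\eta>0$ we obtain $c>0$ such that, w.o.p.,
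\begin{equation}\label{straight}
\text{the $n$-step backbone paths from $0$ with }\max_k|x_k-kv|>\eta n\text{ have total weight}\le e^{-cn}.
\end{equation}
Statements of this kind extend, by union bounds, to polynomially many starting points and to all lengths between $n^{1/4}$ and $n$.

\subsubsection*{Flows}

For $u\in[0,\infty)^\cR$, write $|u|:=\sum_zu_z$ and
\[\Psi(\omega,u):=\sum_zu_z\log\frac{\pi(0,z)e^{f(\omega,z)}|u|}{u_z}\le\|f\|_\infty|u|.\]
In $u$, this function is concave, homogeneous, superadditive and upper semicontinuous. Suppose $\phi:\Omega\to[0,\infty)^\cR$ is bounded, is not a.s.\ zero, vanishes off $\Omega_\infty$, and has zero divergence, meaning $|\phi(\omega)|=\sum_z\phi_z(T_{-z}\omega)$ a.s. Then $\phi\,\mathrm d\PP/\EE|\phi|$ belongs to $\cM$, so
\begin{equation}\label{flow}
\EE\Psi(\omega,\phi(\omega))\le\Gamma(f)\,\EE|\phi|<-\lambda\,\EE|\phi|.
\end{equation}

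If $Z_k(x,y)>0$, choose a $k$-step path from $x$ to $y$ with law $Q$ proportional to the weight. The \emph{flow of $(x,y,k)$} is the array $j(x',z)$ of the expected number of steps $z$ taken from $x'$. It has total mass $k$, and
\begin{equation}\label{gibbs}
\sum_{x'}\Psi(T_{x'}\omega,j(x',\cdot))\ge\log Z_k(x,y).
\end{equation}
Indeed, the difference of the two sides is the relative entropy of $Q$ with respect to the Markov chain with kernel $j(x',z)/|j(x',\cdot)|$.

A bounded random array $j(\omega;x,z)$ supported in a fixed finite set defines
\[\bar j(\omega):=\sum_xj(T_{-x}\omega;x,\cdot).\]
By stationarity, $\EE|\bar j|$ is the expected mass of $j$, and the $L^1$ norm of the divergence of $\bar j$ is at most the expected $\ell^1$ norm of that of $j$. By superadditivity, $\EE\Psi(\omega,\bar j)\ge\EE\sum_x\Psi(T_x\omega,j(\omega;x,\cdot))$.

Take $j$ to be the flow of $(0,0,k)$ on $\Omega_\infty\cap\{Z_k(0,0)>e^{-\lambda k}\}$, and zero elsewhere. By (\ref{flow}) and (\ref{gibbs}), this event is null. Thus, a.s.,
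\begin{equation}\label{loop}
Z_k(x,x)\le e^{-\lambda k}\quad\text{for all $k$ and all $x$ in the backbone}.
\end{equation}

\subsubsection*{Zero velocity}

\begin{lemma}\label{zero}
If $v=0$, there is $c>0$ such that, w.o.p., the backbone paths from $0$ with $n$ steps, all in $\cR_0$, have total weight at most $e^{-cn}$. In particular, $\ell_0\ne0$.
\end{lemma}

\begin{proof}
The \emph{inflated weight} of a $k$-step path is its weight times $e^{\lambda k/2}$. By (\ref{loop}), the loops at a backbone site have bounded total inflated weight. By loop erasure, the backbone paths from $0$ that visit at most $s$ sites have total inflated weight at most $K^s$. Together with (\ref{straight}), this proves the lemma if the span $V_0$ of $\cR_0$ has dimension at most one.

Suppose next that no non-zero step of $\cR_0$ can be open together with another non-zero step. Then open paths with steps in $\cR_0$ follow a single track, which ends at the first site where two non-zero steps are open. So w.o.p.\ they visit at most $\sqrt n$ sites, and the lemma holds again.

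In the remaining case, $\dim V_0\ge2$ and some distinct non-zero steps $z\in\cR_0$ and $z'\in\cR$ can be open together. Fix an integer-valued linear form $g_1$ that vanishes on no non-zero step. A path from $a$ to $b$ is a \emph{bridge} if its steps are in $\cR_0$ and $g_1$ stays between $g_1(a)$ and $g_1(b)$ along it. We claim that a.s., for all $a,b$ and $s\ge1$,
\begin{equation}\label{bridge}
\text{the backbone bridges from $a$ to $b$ inside $\BB(a,s)$ have total inflated weight}\le K^s.
\end{equation}

If $g_1(a)=g_1(b)$, they are loops. Otherwise, choose $y\in\cR_0$ with $g_1(y)\,g_1(b-a)>0$, and let
\[Y:=\{b+ky:k\ge0\}\cup\{a-ky:k\ge1\}.\]
Only boundedly many sites available to a bridge are within distance $r$ of $Y$. Erasing the loops at these sites costs a bounded factor, so we may restrict to bridges that visit each of them at most once. The weight of such a bridge changes by a bounded factor if we resample the environment outside $F:=\BB(a,s+r)\setminus Y$.

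We show that, with positive probability after resampling, $a$ is in the backbone and a firm path of at most $Ks$ steps returns from $b$ to $a$. Then (\ref{bridge}) follows from (\ref{loop}) in the resampled environment.

First we build a fork. Let $y_1:=z$ if $z'$ is not parallel to $z$. Otherwise let $y_1\in\cR_0$ be a step not parallel to $z$. If $z'\notin\cR_0$, let $y_2:=z'$. If $z'\in\cR_0$, take a form $\varphi$ with $\varphi(y_1)=0$ and $\varphi(z')>\varphi(z)$, and let $y_2\in\cR_0$ have $\varphi(y_2)>0$. The fork has three arms, which share only the origin:
\begin{itemize}
\item the first arrives at $0$ with steps $y_1$;
\item the second leaves with the step $z$ and continues with steps $y_1$;
\item the third leaves with $z'$, takes a large fixed number of steps $y_1$, and continues with steps $y_2$.
\end{itemize}

Next, fix an oriented simple closed polygon in $V_0$ with three marked points $0,q_1,q_2$. It should pass through $0$ in direction $y$ and through $q_1$ in direction $y_1$. The half-lines $q_1+\R_+y_2$ and $q_2-\R_+y_2$ should be disjoint and meet it only at their endpoints. A parallelogram with a small detour through $0$ will do.

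Dilate this picture by $Ks$, with $K$ large, and translate it by $a$. Any segment in $a+V_0$ can be followed within bounded distance by a path of comparable length with steps in $\cR_0$. Follow the polygon, using $Y$ near $a$ and a translate of the fork near the image of $q_1$, and erase loops. We get a self-avoiding return path with at most $Ks$ steps. Following the half-lines gives an exit branch, which starts at the fork, and an entry branch, which we stop on the return path. These paths are otherwise disjoint, and they avoid $F$ except for the endpoint $a$.

Let $g:=\ell_0$ if $\ell_0\ne0$, and $g:=h$ otherwise. Prolong the two branches disjointly, so that the exit ends higher in $g$, and the entry starts lower in $g$, than all the other sites involved. If $\ell_0\ne0$, use a step outside $\cR_0$ for this. If $\ell_0=0$, all directions are available and we can go around a large ball. With positive probability all these paths are firm and the translates of the events (\ref{half}) hold at the two far ends. This proves (\ref{bridge}).

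Use (\ref{bridge}) with $s=\eta k$, for a small $\eta$, and (\ref{straight}) for the bridges that leave $\BB(a,\eta k)$. W.o.p., for all $|a|\le Bn$ and $k\le n$, the $k$-step backbone bridges from $a$ have total weight at most $\exp(-ck+Kn^{1/4})$.

Finally, split an $n$-step path as Hammersley and Welsh do \cite{HW}. Cut at the last minimum of $g_1$, then at the last maximum after it, then at the last minimum after that, and so on. Do the same backwards in time. The pieces are bridges, and each value of $|g_1(b-a)|$ occurs at most four times, so there are at most $K\sqrt n$ pieces. The total weight is thus at most $n^{K\sqrt n}\exp(-cn+Kn^{3/4})$. The last assertion of the lemma follows because $\Lambda(f)=0$.
\end{proof}

\subsubsection*{Thin tubes}

If $v\ne0$, choose $g\in\mathcal F$ with $g(v)>0$ and put $C:=C_g$. If $v=0$, put $g:=\ell_0$ and let $C$ be any of the cones. Let $r':=\max_{\BB_r}g$. Take a small $\eta>0$ and write $m:=\lceil\eta n\rceil$. Until the end of this subsection, constants denoted by $K,K_i,A,A',p_i$ do not depend on $\eta$ or $n$.

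An $n$-step path is \emph{regular} if $|x_k-x_0-kv|\le m$ for all $k$, and $g(x_k-x_j)>r'$ whenever $k-j\ge m$. W.o.p., the irregular backbone paths from $0$ have total weight at most $e^{-c(\eta)n}$. For $v\ne0$, this follows from (\ref{straight}). For $v=0$, a failure of the second condition forces a run of at least $m/(r'+2)$ steps in $\cR_0$, and Lemma \ref{zero} and (\ref{uniform}) apply.

Let $K_6$ be a large constant. A triple $(a,b,k)$ is a \emph{crossing} if the following hold.
\begin{itemize}
\item $n/2\le k\le n$ and $|b-a-nv|\le K_6m$.
\item The $k$-step paths from $a$ to $b$ through the slab $\{g(a)\le g<g(b)\}$ that stay within $K_6m$ of $a+[0,n]v$ have total weight at least $e^{-K_6m}$, whatever the environment outside that slab.
\end{itemize}
The point of the next lemma is that its bound does not deteriorate as the tube gets thinner.

\begin{lemma}\label{tube}
There is $p_0>0$ such that, for each small $\eta$ and infinitely many $n$, a crossing with $|a|\le K_6m$ exists with probability at least $p_0$.
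\end{lemma}

\begin{proof}
Call a pair $(x,y)$ \emph{heavy} if the regular backbone paths from $x$ to $y$ have total weight at least $e^{-m}$, and \emph{light} otherwise.

On a regular path, let $i$ minimize $g(x_k)$ over $k\ge m$, and let $j$ be the first maximizer over $k\le n-m$. Then $i<2m$ and $j>n-2m$, and the piece between these times goes through $\{g(x_i)\le g<g(x_j)\}$. At most $2m$ of its steps start within distance $r$ of the complement of this slab. By the pigeonhole principle applied to $(i,j,x_i,x_j)$, each heavy pair yields a crossing with $|a-x|\le2Bm$ and $g(x)<g(a)<g(b)<g(y)$.

Fix $\eps>0$. As $\Lambda(f)=0$, there is $q$ such that $\PP(\cZ^f_{n^2}(0)\ge e^{-\eps n^2})\ge n^{-q}$ for infinitely many $n$. We may restrict to square lengths because deleting $k$ final steps lowers $\cZ^f$ by a factor of at most $e^{k\|f\|_\infty}$.

W.o.p., for all $|x|\le Bn^2$, we have $\cZ_n^f(x)\le e^{\eps n}$, and each light pair $(x,y)$ contributes at most $e^{-c'n}$ to it, where $c'=c'(\eta)>0$. There are $e^{o(n^2)}$ choices for the positions $y_0=0,y_1,\dots,y_n$ at the times $0,n,\dots,n^2$. So, with probability at least $n^{-q}/2$, some such sequence has at most $3\eps n/c'$ light pairs $(y_{i-1},y_i)$.

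If $\eps$ is small, at least $n/2$ of its heavy pairs start at a running maximum of $g(y_i)$. For $v=0$, this is because $g$ never decreases. For $v\ne0$, a heavy pair raises $g$ by at least $ng(v)/2$ and a light one lowers it by at most $Kn$. Hence each light pair accounts for at most $K$ exceptions. The crossings produced by these $n/2$ pairs have disjoint, increasing slabs.

Tile space with cubes of side $m$. Record the cubes that contain the $y_i$, which pairs are light, and which pairs were just selected. A heavy pair has $|y_i-y_{i-1}-nv|\le m$. So the number of records is at most $K_7^n(K/\eta)^{3d\eps n/c'}\le(2K_7)^n$ for small $\eps$.

Let $\tilde p$ be the probability in the statement. Given a record, look for the required crossings one after another, each time taking the one with the least value of $g(b)$. This choice depends only on the environment in $\{g<g(b)\}$, so each search succeeds with conditional probability at most $\tilde p$. We conclude that $n^{-q}/2\le(2K_7)^n\tilde p^{\,n/2}$, and $p_0:=(4K_7)^{-2}$ works.
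\end{proof}

From now on $n$ is large and as in Lemma \ref{tube}. Fix $w\in C$, and put $V:=nv+2Amw$ for a large constant $A$.

\begin{lemma}\label{trial}
There is $p_1>0$ with the following property. Let $x\in\partial\{g\ge t\}$ and $y\in\partial\{g\ge t'\}$ satisfy $|y-x-V|\le m$. Then there is an event $T(x,y)$, of probability at least $p_1$, on which $Z_k(x,y)\ge e^{-Km}$ for some $k\in[n/2,Kn]$. It depends only on the sites of $\{t\le g<t'\}$ within distance $K_8m$ of $x+[0,n]v$.
\end{lemma}

\begin{proof}
Let $T(x,y)$ be the event that there are a crossing $(a,b,k')$ with $|a-x-Amw|\le2K_6m$, a firm path from $x$ to $a$ through $\{t\le g<g(a)\}$, and a firm path from $b$ to $y$ through $\{g(b)\le g<t'\}$, both with at most $Km$ steps. For large $A$, the vectors $a-x$ and $y-b$ belong to $C$.

First select a crossing with the largest value of $g(a)$. This choice depends only on $\{g\ge g(a)\}$, so by Lemma \ref{ptp} the first path exists with conditional probability at least $c_0$. Among the crossings that have such a path, select one with the least value of $g(b)$. This depends only on $\{g<g(b)\}$, so the second path exists with conditional probability at least $c_0$. Hence $p_1:=c_0^2p_0$ works.
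\end{proof}

\subsubsection*{Equivalence of the bounds}

\begin{proof}[Proof of Theorem \ref{lmgf}]
We construct a flow that violates (\ref{flow}). Since $v=0$ or $g(v)>0$, there is a vector $e$ with $g(e)=0$ at distance at least $2K_8+2$ from $\R v$. For a large constant $A'$ and an integer $M$, put
\[V':=V+A'Mmw,\qquad\Phi(i,j):=(i+j)V'+(i-j)Mme.\]
Each $\bi\in\Z^2$ carries $M$ \emph{tubes}. The $s$-th one runs from $\Phi(\bi)+sme$ to $\Phi(\bi)+sme+V$.

For each oriented edge $\mathbf e=(\bi,\bi')$, select $M^2$ highways of width $m/2$, with $g'=g$, one from the end of each tube of $\bi$ to the start of each tube of $\bi'$. By Proposition \ref{highway}, they all exist with probability tending to $1$ as $n\to\infty$. The selection is local and uses only the slabs lying between the slabs of the tubes. Condition on the environment in these intermediate slabs.

A highway arriving at a tube at the site $x$ \emph{links} to a highway leaving that tube from the site $y$ if $T(x,y)$ holds. Links in different tubes are independent. A highway arriving at $\bi$ \emph{feeds} $\mathbf e=(\bi,\bi')$ if it links to at least $p_1M/2$ of the $M$ highways of $\mathbf e$ that leave its tube. This has probability at least $p_1/2$.

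Close $\mathbf e$ unless all highways of $\mathbf e$ and of its adjacent edges exist and, for both edges $\mathbf e'$ leaving $\bi'$,
\begin{itemize}
\item some highway of $\mathbf e$ feeds $\mathbf e'$, and
\item each highway that feeds $\mathbf e$ links to a highway of $\mathbf e$ that feeds $\mathbf e'$.
\end{itemize}
Then $\mathbf e$ is closed with probability at most $6M^2(1-p_1/2)^{p_1M/2}+o(1)$.

The state of $\mathbf e$ depends on the sites within distance $KMm$ of $\Phi(\bi)+[-1,2]V'$. We have $g(e)=0$, $g(V')\ge Mm/K$ and $|V'|\le Kg(V')$. So the range of dependence of the edge states is bounded uniformly in $M,\eta,n$. Fix $M$ so that Lemma \ref{contour} applies for all large $n$.

Along an oriented path without closed edges, we can choose one highway on each edge so that each links to the next. Their starting points $y_1,y_2,\dots$ satisfy
\[Z_{k_i}(y_i,y_{i+1})\ge e^{-KMm}\ge e^{-\lambda k_i/2}\quad\text{for some }k_i\in[n/2,KMn],\]
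provided $\eta$ is small. Fix such an $\eta$, and then $n$.

Apply Lemma \ref{contour} with $s=\lfloor N/2\rfloor$. With probability at least $1/2$, there are $\lceil s/4\rceil$ edge-disjoint such paths, each with at least $N$ edges. On that event, let $j_N$ be the sum of the flows of all their triples $(y_i,y_{i+1},k_i)$. Otherwise put $j_N:=0$.

As $N\to\infty$, the array $j_N$ is uniformly bounded and is supported in a fixed set of $O(N^2)$ sites. Its expected mass is of order $N^2$, and its divergence has $\ell^1$ norm $O(N)$. For fixed $R$, it gives mass $O(N)$ to the sites $x$ for which $\cC_x^+$ or $\cC_x^-$ lies in $\BB(x,R)$, since these occur only near the ends of the paths. By (\ref{gibbs}), the uniformly bounded functions $\phi_N:=N^{-2}\bar j_N$ satisfy
\[\EE\Psi(\omega,\phi_N)\ge-\tfrac\lambda2\,\EE|\phi_N|.\]

Let $\phi$ be a weak limit point of $(\phi_N)$ in $L^2(\PP)$. It is bounded and non-zero, has zero divergence, and vanishes off $\Omega_\infty$. By Mazur's lemma, it is an a.s.\ limit of convex combinations of the $\phi_N$. Concavity and Fatou's lemma then give the last inequality for $\phi$. This contradicts (\ref{flow}), so (\ref{contra}) is impossible.
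\end{proof}

\subsection{Large deviation principle}

\begin{proof}[Proof of Theorem \ref{main}]
We treat the supercritical case. If $\Theta(0)=0$, then $\cC_0^+$ is finite, and only the parts of the argument that concern loop measures are needed.

\emph{Upper bound.} The space $M_1(\Omega\times\cR)$ is compact and $\Gamma=\fI_q^*$. So Theorem \ref{lmgf} and Chebyshev's inequality (see \cite[Theorem 4.5.3]{DZ}) give, for all sites $x$ and closed sets $F$,
\begin{equation}\label{bulk}
\limsup_{n\to\infty}\frac1n\log P_x^\omega(\nu_n\in F,\ X_0,\dots,X_n\text{ are in the backbone})\le-\inf_F\fI_q^{**}.
\end{equation}
By Lemma \ref{tails} and the Borel--Cantelli lemma, $\cC_0^+$ a.s.\ contains only finitely many inaccessible sites. Likewise, for large $n$, every finite $\cC_x^+$ with $|x|\le Bn$ has at most $\sqrt n$ sites.

An open $n$-step path from $0$ is in the backbone during a single time interval, possibly empty. Call this its middle part. It starts at one of finitely many sites. Let $J(x,z)$ count the steps outside the middle part. These are taken from a chain of $O(\sqrt n)$ sites. If the path meets the backbone, each of those sites is alive or accessible.

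The \emph{type} of the path consists of $J$ and of the initial and final times and sites of the middle part. There are $e^{o(n)}$ types. Write $|J|$ for the mass of $J$, and put $H(J):=|J|\,H(J/|J|)$. Changing the kernel to $J(x,z)/|J(x,\cdot)|$ shows that the outer parts of the paths of a given type contribute a factor of at most $e^{-H(J)}$.

Remove from $J$ the loop erasures of the outer parts, which have $O(\sqrt n)$ steps in all. What remains is a balanced array $nt_n\alpha_n$, where $\alpha_n$ is a loop measure. Removing one step increases $H(J)$ by at most $O(\log n)$, so $H(J)\ge nt_nH(\alpha_n)-o(n)$.

Given a closed set $F$, choose for each $n$ the type that contributes most to $P_0^\omega(\nu_n\in F)$. Pass to a subsequence that realizes the upper limit and along which $t_n\to t$, $t_n\alpha_n\to t\alpha$ and $t_nH(\alpha_n)\to s$. If $t=1$, then $\alpha\in F$ and $s\ge\fI^\omega(\alpha)$, as required.

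If $t<1$, the empirical measure of the middle part eventually lies in any given neighborhood of $F':=\{\beta:t\alpha+(1-t)\beta\in F\}$. By (\ref{bulk}), the upper limit is at most $-s-(1-t)\inf_{F'}\fI_q^{**}$. For $\beta\in F'$ with $\fI_q^{**}(\beta)<\infty$, take $\beta_n\to\beta$ in $\cM$ with $H(\beta_n)\to\fI_q^{**}(\beta)$. Since $t_n\alpha_n+(1-t_n)\beta_n\in\cM(\omega)$, we get $s+(1-t)\fI_q^{**}(\beta)\ge\inf_F\fI^\omega$.

\emph{Lower bound.} Say that $(\mu,s)$ is \emph{attainable from $\omega$} if $\liminf\frac1n\log P_0^\omega(\nu_n\in O)\ge-s$ for every open $O\ni\mu$. It suffices to show that $(\mu,H(\mu))$ is attainable for all $\mu\in\cM(\omega)$ with $H(\mu)<\infty$.

A loop measure $\alpha$ with finite entropy is a mixture of stationary measures of irreducible kernels on disjoint finite sets. On a chain, these sets can be visited in some order along fixed open paths. Run each kernel for its share of the time. The usual change of measure shows that $(\alpha,H(\alpha))$ is attainable. This settles (i).

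Let $\mathcal A$ be the closed set of pairs that are attainable from a.e.\ $\omega$ for which $0$ is alive. Let $O$ range over a countable base and $s$ over the rationals. Consider the events
\[\{0\text{ is accessible and }\liminf\tfrac1n\log P_0^\omega(\nu_n\in O)>-s\}.\]
Discard those that are null, and apply Lemma \ref{irreducible} to the others. A fixed number of initial steps does not affect attainability. Hence, off a single null set,
\begin{equation}\label{transfer}
\begin{gathered}
\text{every pair attainable from an accessible site belongs to }\mathcal A,\\
\text{and every pair in $\mathcal A$ is attainable from every alive site.}
\end{gathered}
\end{equation}

Let $\beta\in\cM$ have finite entropy, and let $Q^\omega$ be the law of the walk with kernel $\mathrm d\beta/\mathrm d\beta^1$. Apply the ergodic theorem to this stationary Markov chain. For $\beta^1$-a.e.\ $\omega$, $Q^\omega$-a.s., the measure $\nu_n$ and the averaged log-likelihood ratio with respect to $P_0^\omega$ converge to a pair $\zeta(\omega)$. This pair depends only on $\omega$, and $\int\zeta\,\mathrm d\beta^1=(\beta,H(\beta))$. By change of measure, $\zeta(\omega)$ is attainable from $\omega$, so $\zeta(\omega)\in\mathcal A$.

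Now let $\zeta'=(\mu',s')\in\mathcal A$ and $0<t<1$. For an open $O\ni\mu'$ and $\eps>0$, the sets
\[G_k:=\{\omega:P_0^\omega(\nu_n\in O)\ge e^{-n(s'+\eps)}\text{ for all }n\ge k\}\]
increase to a set of full $\beta^1$-measure. Started from a.e.\ point of $G_k$, the chain visits $G_k$ with a positive limiting frequency. Its first visit after time $tn$ therefore occurs at time $tn+o(n)$. Changing measure up to that time and using the strong Markov property, we find that $t\zeta(\omega)+(1-t)\zeta'$ is attainable from $\beta^1$-a.e.\ $\omega$.

By (\ref{transfer}), it follows that $t\zeta_0+(1-t)\zeta'\in\mathcal A$ for every $\zeta_0$ in the support of the law of $\zeta$. Iterate this and take limits. We see that $\mathcal A$ contains $(\beta,H(\beta))$ and its convex combinations with any element of $\mathcal A$.

Finally, take $\mu$ as in (ii), and split its loop measure into the parts on inaccessible and on accessible sites. The second part, paired with its entropy, is attainable from the first accessible site of the chain, so it lies in $\mathcal A$. The same is then true of its mixture with $\beta$. The walk can realize the inaccessible part first. It ends at one of finitely many alive sites, from which that mixture is attainable. Thus $(\mu,H(\mu))$ is attainable.

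If $\PP(\Omega_\infty)=1$, then (\ref{bulk}) and the lower bound give $\fI^\omega\ge\fI_q^{**}$. The reverse inequality holds because $\cM\subset\cM(\omega)$.
\end{proof}

\section{LDP for the mean velocity}\label{sec:vel}

\begin{proof}[Proof of Corollary \ref{velocity}]
Put $\xi_\mu:=\int z\,\mathrm d\mu$, so that $\xi_{\nu_n}=X_n/n$. By the contraction principle and compactness, the LDP holds, and its rate is the lower semicontinuous regularization of
\[J_q(\xi):=\inf\{H(\mu):\mu\in\cM(\omega),\ \xi_\mu=\xi\}.\]
Every loop measure $\alpha$ has $\xi_\alpha=0$ and $H(\alpha)\ge c_*$.

If $s>c_*$, there is a finite set $S$ that, with positive probability, carries an irreducible stationary measure with entropy below $s$. This event depends only on the environment in $S$. By (\ref{half}), with positive probability it holds and, in addition, a site of $S$ minimizing $h$ is accessible. By Lemma \ref{irreducible}, $\cC_0^+$ contains an accessible translate of $S$ with this property.

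So $c_*$ is approached by loop measures that are allowed in (ii), and
\[J_q(\xi)=\inf\{tc_*+(1-t)H(\beta):0\le t\le1,\ \beta\in\cM,\ (1-t)\xi_\beta=\xi\},\]
with $0\cdot\infty=0$. This function is convex, and its conjugate is $\max(\Gamma(f_\theta),-c_*)$.
\end{proof}

\section{Environments without traps}\label{sec:notrap}

\begin{proof}[Proof of Proposition \ref{notrap}]
\emph{A forward direction.} There is a linear form $u$ such that a.s.\ some step with $u(z)>0$ is open at $0$. For nearest-neighbor steps, see \cite{HS}. In general, let $A$ be the set of sites $\sum_zt_zz$ with $0\le t_z\le1$. Represent $x\in A$ with $\sum_zt_z$ minimal. No non-trivial non-negative combination of the steps with $t_z>0$ vanishes, so some form $u_x$ is positive on all of them. Hence every step with $u_x(z)\le0$ leads from $x$ into $A$. If no $u$ existed, then with positive probability no open step would leave $A$, contradicting $\Theta(0)=1$.

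Call $z$ \emph{forward} if $u(z)>0$. We may assume that the forward steps span $\R^d$. Otherwise we can enlarge their span by adding to $u$ a large form that vanishes on it.

\emph{Steering.} A \emph{rule} uses the environment in a slab $\{0\le u<t\}$ to select an open path of bounded length from $0$ through this slab to a site $Y$ with $u(Y)\ge t$. We claim that the means $\EE Y$ of all rules span $\R^d$.

Suppose a form $\varphi\ne0$ vanishes on them. Considering one-step rules, we find forward steps $y_\pm$ with $\pm\varphi(y_\pm)>0$. Let $z\ne z'$ be non-zero steps that can be open together, with $z$ forward. Put $y:=z$ if they are not parallel, and otherwise let $y$ be a forward step not parallel to them.

Build a tree as follows. The trunk consists of many steps $y$. At its top, one branch takes the step $z$. The other takes $z'$, and then the least number of steps $y$ needed to get higher in $u$ than the top of the trunk. The two tips are distinct. Continue a tip with the larger value of $\varphi$ by steps $y_+$, and the other by steps $y_-$. The pieces do not intersect, so up to any height $t$ the tree is open with positive probability. For large $t$, its two ends have different values of $\varphi$. This yields two rules with different values of $\varphi(\EE Y)$, a contradiction.

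Rules applied one after another use disjoint slabs, so they give independent increments. Mix them and use the law of large numbers. For each $w$ in a non-empty open cone $C'$, there is a.s.\ an infinite open path from $0$ inside $\{u\ge0\}$ with asymptotic direction $w$.

\emph{Blocks.} Normalize $u$ to have norm one. Take $w\in C'$ with $u(w)=1$, and $e\ne0$ with $u(e)=0$ and $\BB(w,3|e|)\subset C'$. Let $S(i,j)$ be the set of sites $x$ within distance $L|e|$ of $L(i+j)w+L(i-j)e$ such that $0\le u(x)-L(i+j)\le B$.

Fix $\delta>0$. Using a finite net of directions, choose $L$ large, and then $\eps$ small, so that the following holds. Each $x\in S(i,j)$ is joined to $S(i+1,j)$, and likewise to $S(i,j+1)$, with probability at least $1-\delta$, by an $\eps$-path through $\BB(x,KL)\cap\{0\le u-L(i+j)<L\}$. Here $K$ does not depend on $\delta$.

Start with one site in each of $S(1,0)$ and $S(0,1)$. Proceed level by level, retaining one reached site in each set that is reached. Close an edge if its connection is attempted and fails. Different levels use disjoint slabs, and within a level the range of dependence is bounded. So Lemma \ref{contour} applies, with $s=1$, when $\delta$ is small. Letting $N\to\infty$ gives $\Theta(\eps)>0$.
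\end{proof}

\end{document}
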